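\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\X}{\mathbb X}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\com}{com}

\title{Global Solutions and Strong Approximation of the Two-Dimensional
Burgers Equation with Space--Time White Noise}
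\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the vector-valued Burgers equation on the two-dimensional
torus, driven by space--time white noise, has a unique global solution for
every viscosity and every noise strength, and that this solution has
moments of all orders. The equation is singular. It has no energy identity,
conservative form or Cole--Hopf transform, and no explicit invariant
measure is known. We also show that an explicit fully discrete exponential
method converges on every finite time interval, almost surely at an
algebraic rate, and in every probability moment faster than any negative
power of the logarithm of the resolution. The main step is a maximum
principle in new coordinates, which are built from damped Burgers flows in
all Galilean frames at once. It shows that a solution of size $M$ needs a
time of order at least $1/\log M$ to double.
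\end{abstract}

\section{Introduction}
Burgers flow under random forcing serves as a simplified model of
compressible turbulence. Many of its uses, from the geometry of shocks to
the large-scale distribution of matter, concern more than one space
dimension \cite{BK,MM}. For space--time white noise, however, the global
solution theory and the numerical analysis have been confined to one
dimension. Already in the plane, the first obstacle to approximating the
solution on a given time interval is that it might explode.

We study the equation
\begin{equation}\label{eq:burgers}
 \dd u=\bigl[\Delta u-(u\cdot\nabla)u\bigr]\dd t+\sigma\dd W,
 \qquad u(0)=u_0,
\end{equation}
for a vector field $u$ on $\T^2=(\R/2\pi\mathbb Z)^2$. Here $W$ is a
cylindrical Wiener process in $L^2(\T^2;\R^2)$ and $\sigma>0$ is
arbitrary. Any other viscosity or side length reduces to this case by
scaling. We aim to rule out explosion, to bound all moments, and to
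construct a strongly convergent discretization.

The one-dimensional equation is by now well understood. Its global
solutions go back to \cite{BCJ,DDT}. Pathwise rates of approximation were
found in \cite{AG,BJ}, and convergence in probability moments in
\cite{JSW}. Cui and Sun \cite{CS} recently obtained algebraic strong rates
from an $L^1$ estimate for the conservative flux, and their paper is our
starting point. Lei and Su \cite{LS} obtained strong rates, also for
rougher noise, through the Cole--Hopf transform. Temporal order almost
$3/4$ in probability is proved in \cite{DGK}.

In higher dimensions, global solutions are known without noise \cite{PR}
and for noise regular enough that the solution is a function
\cite{BGN,BDZZ}. These results rest on the maximum principle. Solutions of
\eqref{eq:burgers} are only distributions. Regularity structures \cite{H}
and paracontrolled calculus \cite{GIP} construct them up to a possible
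explosion time. For the two-dimensional Navier--Stokes equations with the
same noise, explosion was excluded by Da Prato and Debussche \cite{DD},
using a Gaussian invariant measure, and by Hairer and Rosati \cite{HR},
using the energy identity. We know of no such result for
\eqref{eq:burgers}.

Most of the tools just mentioned are lost for \eqref{eq:burgers}. The
nonlinearity is not a divergence, the force is not a gradient, and
\[
 \int_{\T^2}u\cdot(u\cdot\nabla)u\dd x
 =-\frac12\int_{\T^2}|u|^2\operatorname{div}u\dd x
\]
has no sign. The maximum principle survives, but a direct use of it is too
weak. If $Z$ is the stochastic convolution, then $w=u-Z$ formally solves
\[
 \cD w=-(u\cdot\nabla)Z,\qquad \cD=\partial_t+u\cdot\nabla-\Delta .
\]
When $\|w\|_\infty$ has size $M$, only frequencies above $M$ can be treated
perturbatively. The remaining part of $\nabla Z$ has size at least $M$.
This leads at best to $\dot M\le CM^2$, which permits explosion.

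We replace $Z$ by a family of fields. For each constant velocity
$p\in\R^2$, let $\Phi(t,x,p)$ solve the damped Burgers equation
\[
 (\partial_t+p\cdot\nabla-\Delta+\lambda^2)\Phi+(\Phi\cdot\nabla)\Phi
 =\sigma\dot W .
\]
For large $\lambda$ this is a perturbative problem. We define a new unknown
$v$ implicitly by $u=v+\Phi(t,x,v)$. Then
\[
 (\mathrm{Id}+\partial_p\Phi)\cD v
 =\lambda^2\Phi+2\,\partial_j\partial_p\Phi\,\partial_jv
  +\partial_p^2\Phi(\partial_jv,\partial_jv),
\]
and the term $(u\cdot\nabla)Z$ has disappeared. The last two terms can be
played against the dissipation in
$\cD|v|^2=2v\cdot\cD v-2|\nabla v|^2$, provided that $\lambda^2$ is of
order $M\sqrt{\log M}$.

Once the noise is cut off at a frequency polynomial in $M$, the fields
$\Phi$ and $\nabla\partial_p\Phi$ have maximum of order $\log M$. The
argument so far therefore gives $\dot M\le CM\log^2M$, which still permits
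explosion. The local mean square of these fields is only of order $\log M$,
and a further scalar corrector lets us use it in place of the squared
maximum. The outcome, Proposition~\ref{prop:max}, is an integrated form of
\[
 \dot M\le CM\log M .
\]
This excludes explosion. The frequencies above the cutoff are restored by
a short-time stability estimate.

Several ingredients are adapted from earlier work. Subtracting a strongly
damped convolution is a classical device, also used in \cite{CS}. A cutoff
that depends on the size of the solution, combined with a logarithmic
Gronwall inequality, is the strategy of \cite{HR}. Evaluating a
parametrized family of solutions at the unknown comes from the theory of
quasilinear singular equations \cite{OW}. The scalar corrector is a
perturbed test function in the sense of \cite{Ev}. The local theory in
Sections~\ref{sec:noise} and~\ref{sec:local} follows \cite{GIP}, and we
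include it because we need polynomial dependence on the data. The new
element is the change of variables above and the maximum principle that
it yields.

Section~\ref{sec:main} contains the scheme and the two main theorems.
Section~\ref{sec:tools} provides the stochastic and local estimates, and
Section~\ref{sec:max} proves the maximum principle. Global existence and
the moment bounds follow in Section~\ref{sec:global}, and the error
estimates for the scheme in Section~\ref{sec:discrete}.

\section{Main results}\label{sec:main}
Write
\[
 S(t)=e^{t\Delta},\qquad B(v,v')=(v\cdot\nabla)v',\qquad
 \cI g(t)=\int_0^tS(t-r)g(r)\dd r .
\]
Let $\cC^\alpha=B^\alpha_{\infty,\infty}$ be the H\"older--Besov space, let
$\|g\|_T=\sup_{0\le t\le T}\|g(t)\|_\infty$, and let
$\jb k=(1+|k|^2)^{1/2}$. Repeated spatial indices are summed over $1,2$.

Fix an even function $\varphi\in C_c^\infty(\R^2;[0,1])$ that is supported
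in the unit ball and equals one near the origin. Let $\Pi_N$ be the Fourier
multiplier with symbol $\varphi(k/N)$. All cutoff parameters belong to
$\{2,4,8,\dots\}$. Constants may depend on $\sigma,T,u_0,\varphi$ and on
fixed exponents. They do not depend on cutoffs, on step sizes, or on the
size parameters $K,M,R,\Lambda,\lambda$ used below. Set
\[
 Z(t)=\sigma\int_0^tS(t-r)\dd W(r),\qquad Z_N=\Pi_NZ,\qquad
 \xi_N=\sigma\Pi_N\dot W,
\]
and consider
\begin{equation}\label{eq:cutoff}
 \partial_tu_N-\Delta u_N+B(u_N,u_N)=\xi_N,\qquad u_N(0)=u_0 .
\end{equation}
The difference $w_N=u_N-Z_N$ solves
$(\partial_t+u_N\cdot\nabla-\Delta)w_N=-B(w_N+Z_N,Z_N)$. The right-hand
side grows linearly in $w_N$. Hence, for each fixed $N$, the maximum
principle gives a unique global mild solution, and $w_N$ is classical for
$t>0$.

The first theorem shows that these solutions converge globally, with no
counterterm. The definition of a paracontrolled solution is recalled in
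Section~\ref{sec:local}.

\begin{theorem}\label{thm:global}
Let $\sigma,T>0$, let $u_0\in\cC^{-1/50}$ be deterministic, and put
$\rho_N=u_N-S(\cdot)u_0-Z_N$. There are $\beta>0$ and an adapted process
$\rho\in C([0,T]\times\T^2;\R^2)$, with $\rho$ independent of $\varphi$,
such that
\begin{align}
 \sup_N\PP(\|\rho_N\|_T>R)+\PP(\|\rho\|_T>R)&\le Ce^{-R^\beta},
 &&R\ge1,\label{eq:tail}\\
 \PP(\|\rho-\rho_N\|_T>N^{-\gamma})&\le C_\gamma e^{-(\log N)^\beta},
 &&0<\gamma<\tfrac14.\label{eq:rate}
\end{align}
Almost surely, $u=S(\cdot)u_0+Z+\rho$ is the unique paracontrolled solution
of \eqref{eq:burgers} on $[0,T]$. In particular, the solution does not
explode, and $\rho_N\to\rho$ uniformly on $[0,T]\times\T^2$, almost surely
and in $L^q(\Omega)$ for every $q<\infty$.
\end{theorem}

We now discretize \eqref{eq:cutoff} by a tamed form of the accelerated
exponential Euler method \cite{JK}. Let $t_m=m\tau$ with
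$T/\tau\in\mathbb N$, and impose
\begin{equation}\label{eq:mesh}
 J=N^4,\qquad \tau\le J^{-2}.
\end{equation}
Starting from $y_0=\Pi_Ju_0$, define
\begin{equation}\label{eq:scheme}
 \begin{gathered}
 U_m=y_m+Z_N(t_m),\qquad
 y_{m+1}^*=S(\tau)y_m-\int_0^\tau S(r)\Pi_JB(U_m,U_m)\dd r,\\
 y_{m+1}=\frac{y_{m+1}^*}{\max\{1,\|y_{m+1}^*\|_\infty/\log N\}} .
 \end{gathered}
\end{equation}
The scheme is explicit and involves finitely many Fourier modes. The
Gaussian vectors $Z_N(t_m)$ can be sampled exactly.

\begin{theorem}\label{thm:discrete}
Let $u_0\in C^2(\T^2;\R^2)$ be deterministic, let $0<\gamma<\alpha\le1/4$,
and assume \eqref{eq:mesh}. There is $\beta>0$ such that the error
$E_N=\max_{0\le m\le T/\tau}\|u(t_m)-U_m\|_{\cC^{-\alpha}}$ satisfies
\begin{equation}\label{eq:main-discrete}
 \PP(E_N>N^{-\gamma})\le Ce^{-(\log N)^\beta},\qquad
 (\E E_N^q)^{1/q}\le C_qe^{-(\log N)^\beta},\quad 1\le q<\infty .
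\end{equation}
In particular, for any sequence of admissible step sizes, almost surely
$E_N\le N^{-\gamma}$ for all large dyadic $N$.
\end{theorem}

Up to an arbitrarily small loss, the pathwise order in $N$ is that of the
linear error $Z-Z_N$. We have not optimized \eqref{eq:mesh}. Unlike the
one-dimensional rate in \cite{CS}, our rate in probability moments is not
algebraic, because the stability constant in \eqref{eq:iterated} below is
exponential in the size of the solution. Whether an algebraic strong rate
holds in two dimensions is left open.

\section{Preliminary estimates}\label{sec:tools}
We construct the stochastic objects that give meaning to the equation and
prove short-time stability with explicit dependence on the data. We then
estimate the damped flows used in the change of variables.

\subsection{Semigroup, paraproduct and noise estimates}\label{sec:noise}
Let $fg=f\prec g+f\circ g+g\prec f$ be Bony's decomposition, and put
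$\com(f,g,h)=(f\prec g)\circ h-f(g\circ h)$. We use the following standard
bounds; see \cite{BCD,GIP} and \cite[Appendix A]{MW}:
\begin{equation}\label{eq:para}
\begin{aligned}
 \|f\prec g\|_{\cC^{\alpha_2}}&\le C\|f\|_\infty\|g\|_{\cC^{\alpha_2}},\\
 \|f\prec g\|_{\cC^{\alpha_1+\alpha_2}}
 &\le C\|f\|_{\cC^{\alpha_1}}\|g\|_{\cC^{\alpha_2}}&&(\alpha_1<0),\\
 \|f\circ g\|_{\cC^{\alpha_1+\alpha_2}}
 &\le C\|f\|_{\cC^{\alpha_1}}\|g\|_{\cC^{\alpha_2}}&&(\alpha_1+\alpha_2>0),\\
 \|\com(f,g,h)\|_{\cC^{\alpha_1+\alpha_2+\alpha_3}}
 &\le C\|f\|_{\cC^{\alpha_1}}\|g\|_{\cC^{\alpha_2}}\|h\|_{\cC^{\alpha_3}}.
\end{aligned}
\end{equation}
The last line requires $0<\alpha_1<1$ and
$\alpha_2+\alpha_3<0<\alpha_1+\alpha_2+\alpha_3$. For $0<t\le T$, $a\ge0$
and $0<\alpha_1<1$,
\begin{equation}\label{eq:heat}
\begin{gathered}
 \|S(t)f\|_{\cC^{\alpha+a}}\le Ct^{-a/2}\|f\|_{\cC^\alpha},\qquad
 \|S(t)f-f\|_\infty\le Ct^{\alpha_1/2}\|f\|_{\cC^{\alpha_1}},\\
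 \|S(t)(f\prec g)-f\prec S(t)g\|_{\cC^{\alpha_1+\alpha_2+a}}
 \le Ct^{-a/2}\|f\|_{\cC^{\alpha_1}}\|g\|_{\cC^{\alpha_2}} .
\end{gathered}
\end{equation}
Also $\|S(t)f\|_\infty\le Ct^{-a/2}\|f\|_{\cC^{-a}}$ for $a>0$.

In this subsection and the next, we drop the index from $Z_N$ when no
confusion can arise. Define
\begin{gather*}
 X_0=-\cI B(Z,Z),\qquad X_j=-\cI\partial_jZ\quad(j=1,2),\\
 \cR(g)=g^j\circ\partial_jZ+Z^j\circ\partial_jg,\qquad
 \Theta_a=\cR(X_a)\quad(a=0,1,2).
\end{gather*}
We collect these fields in $\X_N=(Z,(X_a),(\Theta_a))$ and use the norm
\[
 \|\X_N\|=\sup_{t\le T}\Bigl(\|Z\|_{\cC^{-1/4}}
 +\sum_{a=0}^2\bigl(\|X_a\|_{\cC^{3/4}}+\|\Theta_a\|_{\cC^{-1/2}}\bigr)\Bigr)
 +\|X_0\|_{C^{1/3}([0,T];L^\infty)} .
\]

\begin{lemma}[Enhanced noise]\label{lem:noise}
For $0<\gamma<1/4$, $N\le N'$ and $R\ge1$,
\[
 \PP(\|\X_N\|>R)+\PP(\|\X_N-\X_{N'}\|>RN^{-\gamma})\le Ce^{-cR^{2/3}} .
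\]
This remains true if $\X_{N'}$ is built from a different cutoff function.
\end{lemma}

\begin{proof}
All fields are stationary in space, vanish at time zero, and lie in the
Wiener chaoses of order at most three. We call $\E|\hat F(t,k)|^2$ the
spectrum of a field $F$. Let $\varepsilon>0$ be arbitrarily small.

The two components of $Z$ are independent. The covariance $C_m(t,r)$ of the
$m$th Fourier coefficient of either component is at most
$C\jb m^{-2}e^{-\jb m^2|t-r|}$. Hence $Z$ has spectrum at most
$C\jb k^{-2}$, and $X_1,X_2$ have spectrum at most $C\jb k^{-4}$. The field
$B(Z,Z)$ is centered. By Wick's formula, the covariance of its $k$th
coefficient at times $r,r'$ is bounded by
\[
 C\sum_{l+m=k}\frac{\jb l^2+\jb m^2}{\jb l^2\jb m^2}\,
 e^{-(\jb l^2+\jb m^2)|r-r'|}.
\]
The integral of this expression in $r'$ is at most
$C\sum_{l+m=k}\jb l^{-2}\jb m^{-2}\le C\jb k^{-2+\varepsilon}$. By Schur's
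test, $X_0$ has spectrum at most $C\jb k^{-4+\varepsilon}$.

The resonant product has a bounded symmetric symbol $\psi(l,m)$, supported
where $\jb l$ and $\jb m$ are comparable. Thus
\begin{equation}\label{eq:theta}
 \hat\Theta_a^i(k)=\sum_{l+m=k}\psi(l,m)
 \bigl[\ii m_j\hat X_a^j(l)\hat Z^i(m)+\ii l_j\hat X_a^i(l)\hat Z^j(m)\bigr].
\end{equation}
The highest chaos component of $\Theta_a$ therefore has spectrum at most
\[
 C\sum_{\jb m\ge c\jb k}\jb m^2\jb m^{-4+\varepsilon}\jb m^{-2}
 \le C\jb k^{-2+\varepsilon}.
\]
For $a=1,2$, the only other component is the mean. Only $j=i$ can
contribute to it, and these terms form the derivative
$\partial_i(X_a^i\circ Z^i)$, with no sum over $i$. The mean is therefore
zero by stationarity.

For $a=0$ there is a first chaos component. If $l+m=k$, the contraction of
$\hat X_0^j(t,l)$ with $\hat Z^i(t,m)$ equals
\[
 -\ii\int_0^te^{-|l|^2(t-r)}C_m(t,r)
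 \bigl[k_i\hat Z^j(r,k)-\delta_{ij}\,m\cdot\hat Z(r,k)\bigr]\dd r .
\]
Under the time integral, the two terms of \eqref{eq:theta} thus produce
$l_i\,m\cdot\hat Z$ and $(l\cdot k)\hat Z^i-l_i\,m\cdot\hat Z$. The
logarithmically divergent parts cancel, and the first chaos component is
\[
 \sum_{l+m=k}\psi(l,m)(l\cdot k)\int_0^te^{-|l|^2(t-r)}C_m(t,r)
 \hat Z^i(r,k)\dd r .
\]
Its $L^2(\Omega)$ norm is at most
$C\sum_{\jb m\ge c\jb k}\jb m^{-3}\le C\jb k^{-1}$.

We now take differences. Replacing a factor $\varphi(m/N)$ by the
difference of the two cutoffs gains $C(\jb m/N)^\gamma$. For $\eta\le1/2$,
taking an increment in $t$ of a kernel $e^{-|m|^2(t-r)}\mathbf1_{r<t}$
gains $C(|t-t'|\jb m^2)^\eta$ in its $L^1(\mathrm dr)$ and
$L^2(\mathrm dr)$ bounds. All the sums above still converge if
$\gamma+2\eta<1$. The time increments of each component of
$\X_N-\X_{N'}$ therefore have spectrum at most
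\begin{equation}\label{eq:spectrum}
 CN^{-2\gamma}|t-t'|^{2\eta}\jb k^{-2-2(s_0-\gamma-2\eta)+\varepsilon},
\end{equation}
where $s_0=0$ for $Z,\Theta_a$ and $s_0=1$ for $X_a$. The same bound with
$\gamma=0$ holds for $\X_N$ itself.

By hypercontractivity, Besov embedding and Kolmogorov's criterion
\cite{MWX}, the bound \eqref{eq:spectrum} gives the estimate
$CN^{-\gamma}$ in $L^2(\Omega;C^{\eta'}_t\cC^{s'})$ for $\eta'<\eta$ and
$s'<s_0-\gamma-2\eta$. We take $\eta$ small, except that for the last term
of the norm we take $\eta$ slightly above $1/3$. Hypercontractivity for
chaos of order three then gives the tail bound.
\end{proof}

In particular, $\X_N$ converges almost surely to a limit $\X$ that does not
depend on $\varphi$.

\subsection{Short-time stability}\label{sec:local}
For a bounded force $f$ and $Z=Z_N$, consider
\begin{equation}\label{eq:w}
 \partial_tw-\Delta w=-B(w+Z,w+Z)+f .
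\end{equation}
Its mild form, started at a time $s$, is
\begin{align}
 w(t)&=S(t-s)\bigl(w(s)-X_0(s)\bigr)+X_0(t)
 -\int_s^tS(t-r)\bigl[w^j\prec\partial_jZ+F\bigr](r)\dd r,\label{eq:mild}\\
 F&=\partial_jZ\prec w^j+Z^j\prec\partial_jw+\partial_jw\prec Z^j
 +\cR(w)+B(w,w)-f .\notag
\end{align}
With $w^\sharp=w-X_0-w^i\prec X_i$, we have
\begin{equation}\label{eq:resonant}
\begin{aligned}
 \cR(w)&=\Theta_0+w^i\Theta_i+\cR(w^\sharp)
 +(\partial_jw^i\prec X_i)\circ Z^j\\
 &\quad+\com(w^i,X_i^j,\partial_jZ)+\com(w^i,\partial_jX_i,Z^j).
\end{aligned}
\end{equation}
We allow two spaces of initial values: $(E,\kappa)=(L^\infty,0)$ and
$(E,\kappa)=(\cC^{-1/50},1/50)$. After shifting the starting time $s$ to
zero, put
\begin{align*}
 \cN_h(w)&=\sup_{0<t\le h}t^{\kappa/2}\Bigl(\|w(t)\|_\infty
 +t^{1/3}\|w(t)\|_{\cC^{2/3}}+t^{2/3}\|w^\sharp(t)\|_{\cC^{4/3}}\Bigr)\\
 &\quad+\sup_{0<r<t\le h}r^{1/3+\kappa/2}
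 \frac{\|w(t)-w(r)\|_\infty}{(t-r)^{1/3}} .
\end{align*}
These expressions also make sense for the limit $\X$. A
\emph{paracontrolled solution} of \eqref{eq:burgers} is a process $u=Z+w$,
with $Z$ the untruncated convolution, such that $\cN_T(w)<\infty$ for
$\kappa=1/50$ and \eqref{eq:mild} holds with the data $\X$, $s=0$,
$w(0)=u_0$ and $f=0$. Here $\cR(w)$ is defined by \eqref{eq:resonant}.

\begin{lemma}[Short-time stability]\label{lem:local}
There is $c_0\in(0,1)$ with the following property. Let $K\ge1$, and let
$w,w'$ solve \eqref{eq:w} from time $s$ with data $(\X_N,f)$ and
$(\X_{N'},f')$. Assume that $\|w(s)\|_E$, $\|w'(s)\|_E$, $\|\X_N\|$ and
$\|\X_{N'}\|$ are at most $K$, and that $|f|,|f'|\le1$. Put $e=w-w'$ and
\[
 \delta=\|e(s)\|_E+\|\X_N-\X_{N'}\|+\sup|f-f'| .
\]
Then, for $s<t\le\min\{T,s+c_0K^{-96}\}$,
\begin{equation}\label{eq:local}
 \|w(t)-S(t-s)w(s)\|_\infty\le CK,\qquad
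 \|e(t)-S(t-s)e(s)\|_\infty\le C\delta .
\end{equation}
\end{lemma}

\begin{proof}
Shift $s$ to zero, so that $X_a(0)$ need no longer vanish. Let $h\le1$ and
$\cN=\cN_h(w)$. Since $Z_N$ is smooth in space, $\cN$ is finite and
continuous in $h>0$.

By \eqref{eq:para}, the three paraproducts in $F$ have regularity $-7/12$.
The last three terms of \eqref{eq:resonant} have regularity $1/6$, and
$\cR(w^\sharp)$ has regularity $1/12$. The products $w^i\Theta_i$ and
$B(w,w)$ have regularity $-1/2$ and $-1/3$. Consequently,
\[
 \|F(r)\|_{\cC^{-7/12}}\le Cr^{-2/3-\kappa}Q,\qquad
 \|(w^j\prec\partial_jZ)(r)\|_{\cC^{-5/4}}\le Cr^{-\kappa/2}Q,
\]
where $Q=K^2(1+\cN)+\cN^2$. We read $\cC^0$ as $L^\infty$ in the next
display. Since $1/24-\kappa>1/48$, the bounds \eqref{eq:heat} give
\begin{equation}\label{eq:duhamel}
\begin{aligned}
 \|\cI F(t)\|_{\cC^a}
 &\le CQ\int_0^t(t-r)^{-\frac7{24}-\frac a2}r^{-\frac23-\kappa}\dd r
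 \le CQt^{\frac1{48}-\frac a2},&&a\in\{0,\tfrac23,\tfrac43\},\\
 \|\cI(w^j\prec\partial_jZ)(t)\|_{\cC^a}
 &\le CQ\int_0^t(t-r)^{-\frac58-\frac a2}r^{-\frac\kappa2}\dd r
 \le CQt^{\frac1{48}-\frac a2},&&a\in\{0,\tfrac23\}.
\end{aligned}
\end{equation}
This controls the first two terms of $\cN$.

For the time increment, use \eqref{eq:mild} started at $r$. The terms
outside the integral contribute at most
$C(t-r)^{1/3}(\|w(r)\|_{\cC^{2/3}}+K)$, and the norm of $w(r)$ has just been
estimated. The same kernels as in \eqref{eq:duhamel} bound the integral in
$L^\infty$ by $CQr^{-1/3-\kappa/2}(t-r)^{1/3+1/48}$.

Finally, $X_j(t)=S(t)X_j(0)-\cI\partial_jZ(t)$ gives
\begin{align*}
 w^\sharp(t)&=S(t)(w(0)-X_0(0))-w^j(t)\prec S(t)X_j(0)-\cI F(t)\\
 &\quad-\int_0^t\bigl[S(t-r)(w^j(r)\prec\partial_jZ(r))
 -w^j(t)\prec S(t-r)\partial_jZ(r)\bigr]\dd r .
\end{align*}
The second term is bounded in $\cC^{4/3}$ by $CK\cN t^{-7/24-\kappa/2}$. In
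the last integrand, add and subtract $w^j(r)\prec S(t-r)\partial_jZ(r)$.
The commutator bound in \eqref{eq:heat} and the time regularity of $w$ then
bound its $\cC^{4/3}$ norm by $CK\cN(t-r)^{-23/24}r^{-1/3-\kappa/2}$.
Altogether,
\[
 \cN\le CK+Ch^{1/48}\bigl(K^2(1+\cN)+\cN^2\bigr).
\]
By continuity in $h$, we obtain $\cN\le CK$ for $h\le c_0K^{-96}$ if $c_0$
is small. The same holds for $w'$.

Every term above is multilinear in $w,w^\sharp,f$ and the components of
$\X_N$. Let $\cN'$ be the norm $\cN_h$ of the pair
$(w-w',w^\sharp-w'^\sharp)$. The same estimates give
\begin{equation}\label{eq:difference}
 \cN'\le C\delta+Ch^{1/48}K^2(\cN'+\delta).
\end{equation}
Hence $\cN'\le C\delta$ after decreasing $c_0$. Both bounds in
\eqref{eq:local} now follow from \eqref{eq:mild} and the case $a=0$ of
\eqref{eq:duhamel}, applied to $w$ and to the difference.
\end{proof}

Suppose in addition that $|w|,|w'|\le K$ on an interval
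$[s,t]\subset[0,T]$. Iterating the lemma with $E=L^\infty$ gives
\begin{equation}\label{eq:iterated}
 \sup_{s\le r\le t}\|w(r)-w'(r)\|_\infty\le e^{CK^{96}}\delta .
\end{equation}

\subsection{Damped Burgers flows in moving frames}\label{sec:damped}
Let $M$ be large, and let the cutoff $n$ and the parameter $\Lambda$
satisfy
\begin{equation}\label{eq:range}
 n\le M^{500},\qquad \log M\le\Lambda\le M^{1/100}.
\end{equation}
Let $I$ be a closed time interval of length $M^{-1/2}$, and set
$\cQ=I\times\T^2\times\{p\in\R^2:|p|\le4M\}$. For
$M^{1/2}\le\lambda\le M$, put
$\cL_p=\partial_t+p\cdot\nabla-\Delta+\lambda^2$. We define functions of
$(t,x,p)\in\cQ$ that vanish at the left endpoint of $I$ by
\begin{equation}\label{eq:correctors}
 \cL_p\zeta=\xi_n,\qquad
 \cL_p\Phi+B(\Phi,\Phi)=\xi_n,\qquad
 \cL_p\chi=|b|^2,\quad\text{where } b=(\zeta,\nabla\partial_p\zeta).
\end{equation}
On these functions, $\nabla$ and $\partial_j$ act on $x$ at fixed $p$.

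\begin{lemma}[Damped flows]\label{lem:correctors}
There are $C$ and $M_0$, depending only on $\sigma$ and $\varphi$, such
that the following holds for $M\ge M_0$. There is an event of probability
at least $1-Ce^{-\Lambda}$, determined by the increments of $W$ in $I$, on
which $\Phi$ exists on $\cQ$ and, throughout $\cQ$,
\begin{align}
 |b|\le C\Lambda,\qquad |\Phi|+|\nabla\partial_p\Phi|&\le C(1+|b|),
 \label{eq:c1}\\
 |\partial_p^j\Phi|&\le C\Lambda^{1/2}\lambda^{-j},&&j=1,2,\label{eq:c2}\\
 |\nabla^i\partial_p^j\chi|&\le C\Lambda\lambda^{i-j-2},
 &&i=0,1,\quad j=0,1,2.\label{eq:c3}
\end{align}
The functions $\Phi-\sigma\Pi_nW$ and $\chi$ are continuously
differentiable in $t$ and smooth in $(x,p)$.
\end{lemma}

\begin{proof}
We use the variables $(\lambda^2t,\lambda x,p/\lambda)$, multiply $\chi$ by
$\lambda^2$, and let $I$ start at zero. In two dimensions this
transformation preserves the strength of the white noise. The damping
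becomes one, the nonlinearity becomes $\lambda^{-1}B(\Phi,\Phi)$, and $b$
is unchanged. We must prove \eqref{eq:c1}--\eqref{eq:c3} without the powers
of $\lambda$. The inverse of the linear operator is now
\[
 \cG g(t,x,p)=\int_0^te^{-r}\bigl(S(r)g(t-r,\cdot,p)\bigr)(x-rp)\dd r .
\]
On the $k$th mode its kernel is $e^{-r(\jb k^2+\ii p\cdot k)}$. Each
derivative in $p$ multiplies this kernel by a factor of size at most
$r|k|$. All bounds below are therefore uniform in $p$.

\emph{Variances.}
The frequencies lie in $\lambda^{-1}\mathbb Z^2$. We write
$\int\mathrm dk$ for $\lambda^{-2}\sum_k$, and we now call
$\lambda^2\E|\hat F(k)|^2$ the spectrum, so that its integral is
$\E|F(x)|^2$. By It\^o's isometry, $\partial_p^j\zeta$ has spectrum at most
\[
 C\mathbf1_{|k|\le n}\int_0^\infty(r|k|)^{2j}e^{-2r\jb k^2}\dd r
 \le C\mathbf1_{|k|\le n}\jb k^{-2-2j}.
\]
Thus $\partial_p\zeta$, $\partial_p^2\zeta$ and each Littlewood--Paley block
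of $\partial_p^j\zeta$, $j\le2$, have variance at most $C$. The fields
$\partial_p^jb$, $j\le2$, have spectrum at most
$C\mathbf1_{|k|\le n}\jb k^{-2}$, and hence variance at most $C\log M$.

It follows that $\partial_p^j|b|^2$ has a spatially constant mean, bounded
by $C\log M$. By Wick's formula, its centered part has spectrum at most
\[
 C\int\jb l^{-2}\jb{k-l}^{-2}\dd l\le C\jb k^{-1}.
\]
For $i\le1$ and $j\le2$ we have
$\int_0^\infty|k|^i(r|k|)^je^{-r\jb k^2}\dd r\le C\jb k^{-1}$. By Leibniz'
rule and Minkowski's inequality, $\nabla^i\partial_p^j\chi$ has mean bounded
by $C\log M$, and its centered part has spectrum at most $C\jb k^{-3}$.
In particular, \emph{the variance of $\nabla^i\partial_p^j\chi$ is bounded
independently of $M$}.

The fields $\partial_p^jB(\zeta,\zeta)$, $j\le2$, are centered, since
$\E B(\zeta,\zeta)=0$ for every $p$. Their spectrum is at most
$C\int_{|l|\le n}\jb l^{-2}\dd l\le C\log M$. Their blocks at frequency
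$2^m$ therefore have variance at most $C4^m\log M$, and vanish if
$2^m>Cn$.

\emph{Suprema.}
Let $F$ be any of the centered fields just considered. It belongs to the
chaos of order $d\in\{1,2\}$. Suppose that its variance is at most $a^2$,
where $a\ge1$. The rescaled set $\cQ$ has diameter at most $M^C$. Since
there are only polynomially many modes,
$\|F(z)-F(z')\|_{L^2(\Omega)}\le M^C|z-z'|^{1/2}$ on $\cQ$.

By hypercontractivity, $\|F(z)\|_{L^\Lambda(\Omega)}\le Ca\Lambda^{d/2}$.
Choose a net of mesh $M^{-C'}$ with $C'$ large. Taking the maximum over the
net costs a factor $M^{C''/\Lambda}\le e^{C''}$ in $L^\Lambda(\Omega)$.
Kolmogorov's criterion bounds the oscillation between net points by
$C\Lambda^{d/2}$ in the same norm. Markov's inequality gives
\begin{equation}\label{eq:sup}
 \PP\Bigl(\sup_{\cQ}|F|>Ca\Lambda^{d/2}\Bigr)\le e^{-\Lambda}.
\end{equation}
This argument uses only $\Lambda\ge\log M$. It also treats $O(\log M)$
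normalized blocks at once, by including the block index in the net.

Put $\varepsilon=10^{-5}$, so that $n^\varepsilon\le M^{1/200}$. Outside an
event of probability $Ce^{-\Lambda}$, we obtain \eqref{eq:c3} and
\begin{gather}
 |b|\le C(\Lambda\log M)^{1/2}\le C\Lambda,\qquad
 |\partial_p\zeta|+|\partial_p^2\zeta|\le C\Lambda^{1/2},\label{eq:zeta1}\\
 \|\partial_p^j\zeta\|_{\cC^\varepsilon}
 +\|\partial_p^jB(\zeta,\zeta)\|_{\cC^{\varepsilon-1}}
 \le Cn^\varepsilon\Lambda^{3/2}\le M^{1/10},\qquad j\le2,\label{eq:zeta2}
\end{gather}
uniformly in $(t,p)$.

\emph{The nonlinear flow.}
Write $\Phi=\zeta+Y$. Then
\begin{equation}\label{eq:Y}
 Y=-\lambda^{-1}\cG\bigl[B(\zeta,\zeta)+B(\zeta,Y)+B(Y,\zeta)+B(Y,Y)\bigr].
\end{equation}
Let $\|g\|_{(\alpha)}=\max_{j\le2}\sup_{t,p}\|\partial_p^jg\|_{\cC^\alpha}$.
Translations preserve $\cC^\alpha$, so the Schauder estimate gives
$\|\cG g\|_{(1+\varepsilon)}\le C\|g\|_{(\varepsilon-1)}$. Indeed, on the
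block at frequency $2^m$, the kernel of $\cG$ and its $p$-derivatives
contribute at most $C\int_0^\infty(r2^m)^je^{-cr4^m}\dd r\le C4^{-m}$. By
\eqref{eq:para} and Leibniz' rule,
\begin{align*}
 \|B(\zeta,Y)+B(Y,\zeta)\|_{(\varepsilon-1)}
 &\le C\|\zeta\|_{(\varepsilon)}\|Y\|_{(1+\varepsilon)},\\
 \|B(Y,Y')\|_{(\varepsilon-1)}
 &\le C\|Y\|_{(1+\varepsilon)}\|Y'\|_{(1+\varepsilon)} .
\end{align*}
These estimates hold on $\R^2$, so their constants do not depend on the
period. Since $\lambda^{-1}M^{1/10}\le M^{-2/5}$, it follows from
\eqref{eq:zeta2} that the right-hand side of \eqref{eq:Y} is a contraction
on $\{\|Y\|_{(1+\varepsilon)}\le1\}$ for large $M$. The fixed point
satisfies $|\nabla^i\partial_p^jY|\le C$ for $i\le1$ and $j\le2$. With
\eqref{eq:zeta1}, this proves \eqref{eq:c1} and \eqref{eq:c2}. The last
assertion follows from parabolic regularity, because $\zeta$ is smooth in
$(x,p)$, with all these derivatives continuous in time.
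\end{proof}

\section{A maximum principle with logarithmic loss}\label{sec:max}
This section contains the central estimate. We state it for paths that may
jump slightly, so that it can later absorb the frequencies above $n$.

A \emph{broken solution with cutoff $n$} on $[s,t]$ is a right-continuous
path $u$ in $C(\T^2;\R^2)$ with two properties. It has finitely many jumps,
whose supremum norms sum to at most one. Between the jumps it is a mild
solution of $\partial_tu-\Delta u+B(u,u)=\xi_n$.

\begin{proposition}[Maximum principle]\label{prop:max}
There are $C$ and $M_0$, depending only on $\sigma$ and $\varphi$, with the
following property. Let $M\ge M_0$, assume \eqref{eq:range}, and let $I$ be
a closed interval of length $M^{-1/2}$. There is an event
$\Omega_I(\Lambda)$ of probability at least $1-Ce^{-\Lambda}$, determined
by the increments of $W$ in $I$, on which the following holds. Every broken
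solution with cutoff $n$ on any $[s,t]\subset I$ with
$\|u(s)\|_\infty\le M$ satisfies
\begin{equation}\label{eq:max}
 \|u(t)\|_\infty^2\le\|u(s)\|_\infty^2+C\Lambda M^{3/2}.
\end{equation}
\end{proposition}

\begin{proof}
Choose
\[
 \lambda^2=AM\Lambda^{1/2},
\]
where the constant $A\ge1$ will be fixed below, and let
$\Omega_I(\Lambda)$ be the event of Lemma~\ref{lem:correctors}. Until $A$
is fixed, the constants $C$ do not depend on it, although $M_0$ may.

We may assume that $|u|\le3M$ on $[s,t]$. Indeed, this bound holds up to
and including the first time at which $\|u\|_\infty\ge2M$. For large $M$,
the estimate \eqref{eq:max} up to that time shows that there is no such
time.

\emph{Change of variables.}
By \eqref{eq:c1} and \eqref{eq:c2}, we have $|\Phi|\le C\Lambda<M$ and
$|\partial_p\Phi|\le1/2$. Hence $p\mapsto u(t,x)-\Phi(t,x,p)$ is a
contraction of the ball $\{|p|\le4M\}$ into its interior. Let $v(t,x)$ be
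its fixed point, so that
\[
 u=v+\Phi(t,x,v).
\]
The value of $v$ is a $2$-Lipschitz function of the value of $u$. Between
jumps, $u-\sigma\Pi_nW$ and $\Phi-\sigma\Pi_nW$ are continuously
differentiable in time. The noise thus cancels in the equation that defines
$v$. By the implicit function theorem, $v$ is $C^1$ in time and smooth in
space, and no It\^o correction occurs.

Let $\cD=\partial_t+u\cdot\nabla-\Delta$. For a function $g(t,x,p)$, the
chain rule and the relation $u=v+\Phi$ give
\begin{equation}\label{eq:chain}
\begin{aligned}
 \cD[g(t,x,v)]&=(\cL_p-\lambda^2+\Phi\cdot\nabla)g+\partial_pg\,\cD v\\
 &\quad-2\,\partial_j\partial_pg\,\partial_jv
 -\partial_p^2g(\partial_jv,\partial_jv),
\end{aligned}
\end{equation}
with the right-hand side evaluated at $p=v$. Take $g=\Phi$ and use
$\cD u=\xi_n$ and \eqref{eq:correctors}. After cancelling $\xi_n$, we get
\[
 (\mathrm{Id}+\partial_p\Phi)\cD v
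 =\lambda^2\Phi+2\,\partial_j\partial_p\Phi\,\partial_jv
 +\partial_p^2\Phi(\partial_jv,\partial_jv).
\]
By \eqref{eq:c1}, \eqref{eq:c2} and the choice of $\lambda$,
\[
 |\cD v|\le C(1+|b|)\bigl(\lambda^2+|\nabla v|\bigr)
 +\frac{C}{AM}|\nabla v|^2 .
\]
Young's inequality therefore provides a constant $C_1$, independent of $A$,
such that
\begin{equation}\label{eq:Dv}
 9M|\cD v|\le\Bigl(\frac12+\frac CA\Bigr)|\nabla v|^2
 +C_1M^2(1+|b|^2)+\lambda^4 .
\end{equation}

\emph{The corrected square.}
With this constant $C_1$, define
\[
 V=|v|^2-C_1M^2\chi(t,x,v).
\]
By \eqref{eq:c3}, $M^2|\partial_p\chi|\le CM^{1/2}\Lambda^{1/4}$ and
$M^2|\chi|\le CM\Lambda^{1/2}$. For large $M$ it follows that
\begin{equation}\label{eq:V}
 |2p-C_1M^2\partial_p\chi|\le9M\ \text{ on }\cQ,\qquad
 \bigl|V-|u|^2\bigr|\le CM\Lambda .
\end{equation}
Apply \eqref{eq:chain} with $g=\chi$ and use $\cL_p\chi=|b|^2$. This gives
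\begin{align*}
 \cD V&=-2|\nabla v|^2+(2v-C_1M^2\partial_p\chi)\cdot\cD v-C_1M^2|b|^2\\
 &\quad+C_1M^2\bigl[\lambda^2\chi-\Phi\cdot\nabla\chi
 +2\,\partial_j\partial_p\chi\,\partial_jv
 +\partial_p^2\chi(\partial_jv,\partial_jv)\bigr].
\end{align*}
By \eqref{eq:V}, the second term is bounded by the right-hand side of
\eqref{eq:Dv}. The two terms containing $|b|^2$ then cancel. By
\eqref{eq:c1} and \eqref{eq:c3}, the second line is at most
\begin{align*}
 &CM^2\Lambda\bigl(1+\Lambda\lambda^{-1}+\lambda^{-2}|\nabla v|
 +\lambda^{-4}|\nabla v|^2\bigr)\\
 &\qquad\le CM^2\Lambda+CM\Lambda^{1/2}|\nabla v|+\frac C{A^2}|\nabla v|^2
 \le CM^2\Lambda+\Bigl(\frac12+\frac C{A^2}\Bigr)|\nabla v|^2 .
\end{align*}
Since $\lambda^4=A^2M^2\Lambda$, we arrive at
\[
 \cD V\le\Bigl(-1+\frac CA+\frac C{A^2}\Bigr)|\nabla v|^2
 +(C+A^2)M^2\Lambda .
\]
Fix $A$ so large that the first coefficient is negative. Then
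$\cD V\le CM^2\Lambda$.

By the scalar maximum principle, $\max_xV$ grows at rate at most
$CM^2\Lambda$ between jumps. By the first bound in \eqref{eq:V}, the jumps
increase it by at most $18M$ in total. Since $t-s\le M^{-1/2}$, the second
bound in \eqref{eq:V} yields \eqref{eq:max}.
\end{proof}

\section{Solution moments and global convergence}\label{sec:global}
We first deduce from Proposition~\ref{prop:max} a lower bound on the
doubling time of $w_N=u_N-Z_N$, uniformly in $N$. Summing it over dyadic
levels gives the tail estimate. Lemma~\ref{lem:local} then gives
convergence.

\begin{proposition}[Doubling time]\label{prop:doubling}
There is $c_1>0$ such that, for every $N$ and every sufficiently large
dyadic $M$, there is an event $\Omega_M$ with
$\PP(\Omega_M^c)\le Ce^{-M^{1/200}}$ on which the following holds. If
$0<s<t\le T$ and
\[
 \|w_N(s)\|_\infty\le\frac M4,\qquad
 \sup_{s\le r\le t}\|w_N(r)\|_\infty=\|w_N(t)\|_\infty=\frac M2,
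\]
then $t-s\ge c_1/\log M$. The constants and the lower threshold for $M$ do
not depend on $N$.
\end{proposition}

\begin{proof}
Put $n=\min\{N,M^{500}\}$. Cover $[0,T]$ by $\lceil TM^{1/2}\rceil$
consecutive intervals $I$ of length $M^{-1/2}$. Let $\Omega_M$ be the event
on which all of the following hold:
\begin{enumerate}
\item[(i)] $\|\X_N\|,\|\X_n\|\le M$, $\|\X_N-\X_n\|\le M^{-99}$ and
$\|Z_n\|_T\le M/100$;
\item[(ii)] every event $\Omega_I(M^{1/100})$ occurs;
\item[(iii)] at most $M^{1/4}$ of the events $\Omega_I(\log M)$ fail.
\end{enumerate}
The difference in (i) vanishes unless $n=M^{500}$. By Lemma~\ref{lem:noise}
with $\gamma=1/5$ and $R=M$, the conditions on $\X_N$ and $\X_n$ fail with
probability at most $Ce^{-cM^{2/3}}$. The field $Z_n$ has variance at most
$C\log M$. The argument for \eqref{eq:sup}, with $\Lambda=M$, shows that
the condition on $Z_n$ fails with probability at most $e^{-M}$. Condition
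(ii) fails with probability at most $CM^{1/2}e^{-M^{1/100}}$. The events in
(iii) are independent and each fails with probability at most $C/M$. Hence
(iii) fails with probability at most $(CM^{-1/2})^{M^{1/4}}$. This proves
the bound on $\PP(\Omega_M^c)$.

Work on $\Omega_M$, and divide $[s,t]$ into at most $CM^{96}$ steps of
length at most $c_0M^{-96}$. On each step, solve the equation with cutoff
$n$, starting from the value of $w_N+Z_n$ at the left endpoint. By
Lemma~\ref{lem:local} with $K=M$ and $E=L^\infty$, the result differs from
$w_N+Z_n$ at the right endpoint by at most $CM^{-99}$. These errors sum to
at most $CM^{-3}\le1$. Resetting the path to $w_N+Z_n$ at the end of every
step, we obtain a broken solution $\tilde u$ with cutoff $n$ such that
\[
 \|\tilde u(s)\|_\infty\le0.26M,\qquad \|\tilde u(t)\|_\infty\ge0.49M .
\]

Suppose that $t-s<c_1/\log M$. We apply Proposition~\ref{prop:max}
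successively on the intervals $I$ that meet $[s,t]$, with
$\Lambda=\log M$ where possible and $\Lambda=M^{1/100}$ otherwise. The
increments in \eqref{eq:max} sum to at most
\[
 CM^{3/2}\Bigl[\bigl((t-s)M^{1/2}+2\bigr)\log M+M^{1/4+1/100}\Bigr]
 \le\frac{M^2}{100},
\]
if $c_1$ is small and $M$ is large. By induction, the hypothesis
$\|\tilde u\|_\infty\le M$ holds at the start of each application. We
conclude that $0.49^2\le0.26^2+0.01$, which is false.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:global}}]
The exponent $\beta>0$ may decrease from line to line.

\emph{Tail bound.}
Let $K$ be large and put $h=c_0K^{-96}$. By \eqref{eq:heat},
\begin{equation}\label{eq:initial}
 \|S(t)u_0\|_\infty\le Ch^{-1/100}\le K/2,\qquad h\le t\le T .
\end{equation}
Let $j_0$ be the least integer with $2^{j_0}\ge K^2$. Consider the event
\[
 \{\|\X_N\|\le K\}\cap\bigcap_{j\ge j_0}\Omega_{2^j}.
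\]
Its complement has probability at most $Ce^{-K^c}$. On this event,
Lemma~\ref{lem:local} with $E=\cC^{-1/50}$ gives $\|\rho_N\|_h\le CK$.
Hence $\|w_N(h)\|_\infty<2^{j_0-1}$.

For $j\ge j_0$, let $T_j$ be the first time after $h$ at which
$\|w_N\|_\infty=2^{j-1}$. If $T_j\le T$, then
Proposition~\ref{prop:doubling} gives
\[
 T\ge\sum_{i=j_0+1}^j(T_i-T_{i-1})
 \ge\frac{c_1}{\log2}\sum_{i=j_0+1}^j\frac1i
 \ge\frac{c_1}{\log2}\log\frac{j+1}{j_0+1}.
\]
Thus $j\le Cj_0$. Together with \eqref{eq:initial}, this shows that
$\|\rho_N\|_T\le K^C$, and \eqref{eq:tail} follows for $\rho_N$.

\emph{Convergence.}
Fix $\gamma<\gamma'<1/4$, let $N$ be large, and take
$K=(\log N)^{1/100}$. By the tail bound and Lemma~\ref{lem:noise}, outside
an event of probability $Ce^{-(\log N)^\beta}$ we have
\[
 \|\rho_N\|_T,\|\rho_{2N}\|_T\le K/2,\qquad
 \|\X_N\|,\|\X_{2N}\|\le K,\qquad
 \|\X_N-\X_{2N}\|\le KN^{-\gamma'} .
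\]
Apply \eqref{eq:local} on $[0,h]$. By \eqref{eq:initial}, we can apply
\eqref{eq:iterated} on $[h,T]$. We obtain
\[
 \|\rho_N-\rho_{2N}\|_T\le e^{C(\log N)^{0.96}}N^{-\gamma'} .
\]
Both these bounds and the exceptional probabilities are summable over
dyadic $N$. Hence $\rho_N$ converges almost surely, uniformly on
$[0,T]\times\T^2$, to an adapted continuous process $\rho$. Summing from
$N$ onward gives \eqref{eq:rate}, and Fatou's lemma gives \eqref{eq:tail}
for $\rho$. The tail bound upgrades the convergence to every
$L^q(\Omega)$. The same comparison for two cutoff functions shows that
$\rho$ does not depend on $\varphi$.

\emph{Identification of the limit.}
Almost surely, $\X_N\to\X$ and $\sup_N\|\rho_N\|_T<\infty$. We can
therefore cover $[0,T]$ by finitely many overlapping intervals on which
the proof of Lemma~\ref{lem:local} applies for all $N$. By
\eqref{eq:difference}, the pairs $(w_N,w_N^\sharp)$ converge in the norm
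$\cN_T$. We may thus pass to the limit in \eqref{eq:mild} and
\eqref{eq:resonant}, so $u$ is a paracontrolled solution. The derivation
of \eqref{eq:difference} also applies to any two paracontrolled solutions,
with $K$ a bound for their norms and for $\|\X\|$. Applying it with
$\delta=0$ on successive short intervals gives uniqueness.
\end{proof}

\section{Convergence of the fully discrete method}\label{sec:discrete}
On an event of high probability, the scheme solves \eqref{eq:w} with a
small force and the taming is inactive. On the complement, the taming and
the moments from Theorem~\ref{thm:global} control the error.

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:discrete}}]
Write $w=u-Z$, let $K=(\log N)^{1/100}$, and fix $\gamma<\gamma'<\alpha$.
Since $u(t_m)-U_m=w(t_m)-y_m+(Z-Z_N)(t_m)$, the taming gives the crude
bound
\begin{equation}\label{eq:crude}
 E_N\le C\bigl(\|w\|_T+\log N\bigr)
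 +\sup_{t\le T}\|(Z-Z_N)(t)\|_{\cC^{-\alpha}} .
\end{equation}
It therefore suffices to consider large $N$.

Let $[\,\cdot\,]$ denote the norm of the parabolic H\"older space
$C^{1/4,1/2}_{t,x}$. Let $G_N$ be the event on which
\begin{gather}
 \|w_N\|_T\le K-1,\qquad \|\X_N\|\le K,\notag\\
 \|w-w_N\|_T+\sup_{t\le T}\|(Z-Z_N)(t)\|_{\cC^{-\alpha}}\le N^{-\gamma'},
 \label{eq:good1}\\
 \|\nabla^iZ_N\|_T\le N^{i+1/10},\qquad [\nabla^iZ_N]\le N^{i+3/5},
 \qquad i=0,1.\label{eq:good2}
\end{gather}
By the spectral bounds for $Z$ in the proof of Lemma~\ref{lem:noise}, each
Gaussian norm here has an expectation smaller than its threshold by a
power of $N$. Gaussian concentration, Lemma~\ref{lem:noise} and
Theorem~\ref{thm:global} give $\PP(G_N^c)\le Ce^{-(\log N)^\beta}$.

Let $\lfloor t\rfloor=t_m$ for $t_m\le t<t_{m+1}$. Define the interpolation
of the untamed scheme by
\[
 \tilde y(t)=S(t)\Pi_Ju_0-\int_0^tS(t-r)\Pi_J
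 B(\tilde U,\tilde U)(\lfloor r\rfloor)\dd r,\qquad
 \tilde U=\tilde y+Z_N .
\]
It solves \eqref{eq:w} with the force
\[
 f(t)=B(\tilde U,\tilde U)(t)-\Pi_JB(\tilde U,\tilde U)(\lfloor t\rfloor).
\]
Work on $G_N$. Let $t_*$ be the first time at which
$\|\tilde y-w_N\|_\infty=1$, or $T$ if there is no such time. All norms in
the next two paragraphs are taken on $[0,t_*]$, where $|\tilde y|\le K$.

Let $H$ be the norm of $\tilde y$ in the parabolic space
$C^{3/4,3/2}_{t,x}$. Interpolation gives
$\sup|\nabla\tilde y|\le CK^{1/3}H^{2/3}$ and
$[\tilde y]\le CK^{2/3}H^{1/3}$. The operators $\Pi_J$ are uniformly
bounded on $L^\infty$, and $\cI$ maps $L^\infty_{t,x}$ into
$C^{3/4,3/2}_{t,x}$. By \eqref{eq:good2},
\[
 H\le C\bigl(1+\sup|B(\tilde U,\tilde U)|\bigr)
 \le CN^{1/10}\bigl(K^{1/3}H^{2/3}+N^{11/10}\bigr).
\]
Thus $H\le CN^{6/5}$. It follows that $\tilde U$ satisfies the bounds
\eqref{eq:good2} up to a constant factor, and so
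$[B(\tilde U,\tilde U)]\le CN^{17/10}$. By \eqref{eq:mesh},
\[
 \sup|f|\le CN^{17/10}\bigl(J^{-1/2}+\tau^{1/4}\bigr)\le CN^{-3/10}.
\]

We also have $\|\Pi_Ju_0-u_0\|_\infty\le CJ^{-2}$. Applying
\eqref{eq:iterated} to $\tilde y$ and $w_N$, we obtain
\[
 \sup|\tilde y-w_N|\le e^{C(\log N)^{0.96}}N^{-3/10}\le N^{-1/4}
\]
for large $N$. Therefore $t_*=T$. Since $\|\tilde y\|_T\le K\le\log N$, the
taming in \eqref{eq:scheme} is never active, and $y_m=\tilde y(t_m)$ for
all $m$.

Together with \eqref{eq:good1}, this gives
$E_N\le CN^{-\gamma'}\le N^{-\gamma}$ on $G_N$, which is the first bound in
\eqref{eq:main-discrete}. By \eqref{eq:crude}, \eqref{eq:tail} and the
Cauchy--Schwarz inequality,
\[
 (\E E_N^q)^{1/q}\le N^{-\gamma}+C_q(\log N)\,\PP(G_N^c)^{1/(2q)}
 \le C_qe^{-(\log N)^{\beta/2}},
\]
where we may assume $\beta\le1$. Replacing $\beta$ by $\beta/2$ proves the
second bound. The almost sure statement follows from the Borel--Cantelli
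lemma.
\end{proof}

\end{document}
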